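\documentclass[11pt]{article}
\usepackage{latexsym,amssymb,amsmath,amsthm,times}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\newtheorem{assump}{Assumption}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{The Price of Implementation Delay Under Model Uncertainty:\\
An Algebraic Rate for Degenerate Isaacs Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We obtain two results. First, we bound the loss that an implementation delay $\Delta$ causes to a decision maker who does not trust her model. She controls the drift and the volatility of a diffusion in $\R^d$, and so does an opponent who has no delay. For bounded Lipschitz data, without ellipticity or convexity, the loss is at most a constant times an explicit power of $\Delta$. Unless the discount rate is small, the power depends on $d$ alone, and costly impulses may be included. Second, the same estimate gives an algebraic error bound for semi-Lagrangian approximations of general degenerate Isaacs equations, for which, to our knowledge, no rate was available. The proof lifts the state to the graph of the gradient of the value function and uses a convex barrier obtained from optimal transport.
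\end{abstract}

\section{Introduction}

Time passes between a decision and its effect. Plants have to be built, dismissals have to be announced, and interventions have to be approved. Bar-Ilan and Strange \cite{BS} showed that such lags can change investment behavior substantially. Bayraktar and Egami \cite{BE} studied impulse control of a one-dimensional diffusion with a delay. They found the best threshold and band policies and measured the effect of the delay numerically, for a central bank and for a firm adjusting its labor force. For translation invariant dynamics the pending orders can be absorbed into the state; see Bar-Ilan and Sulem \cite{BSu} and {\O}ksendal and Sulem \cite{OS}. In general they cannot, and the dimension of the problem grows with their number, as in Bruder and Pham \cite{BP}. Hamad\`ene and Hdhiri \cite{HH} treat impulses whose size is chosen at execution, and Saporito and Zhang \cite{SZ} derive an infinite-dimensional equation for control with delayed information.

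Exact solutions being rare, one would like to know how much a short delay can cost in general. The question is most pressing when the decision maker is unsure of the drift and the volatility and evaluates her policy in the worst case (see e.g.\ \cite{EJ}). She then plays against an opponent who sees her outdated action and exploits it at once. Let $V$ be the value of this game without delay, and $V_\Delta$ the value with delay $\Delta$. We prove that
\begin{equation}\label{eq:intro}
0\le V-V_\Delta\le C\,\Delta^{\frac{1}{18(d+1)(3d+17)}}
\end{equation}
for bounded Lipschitz data and a sufficiently large discount rate. For every positive discount rate the bound holds with a smaller positive exponent. Both players may control the volatility, and the volatility may degenerate. The strategy that achieves the bound is computed from a problem in $d$ variables. A bound of the same type holds when the controller can also give impulses, subject to the restriction of \cite{BE} that at most one is pending.

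The difficulty is a familiar one in numerical analysis. The function $V$ solves an Isaacs equation, which is neither convex nor concave in $D^2V$. Monotone approximations of it converge, by Fleming and Souganidis \cite{FS} and Barles and Souganidis \cite{BaS}, but those proofs give no rate. For a single controller, rates follow from Krylov's method of shaking the coefficients \cite{K99}; see also \cite{BJ,JPR}. That method mollifies a solution and relies on convexity. For non-convex equations Caffarelli and Souganidis \cite{CS} obtained an algebraic rate under uniform ellipticity, with an exponent that depends on the ellipticity constants. Krylov \cite{K15} and Turanova \cite{T} extended their result. For degenerate equations we know of rates only in one dimension \cite{J04} and for special structures such as obstacle problems \cite{BMZ,J06}. Bounds on the cost of delay in discrete time, such as \cite{LMBR}, assume a Lipschitz policy, which is not available here. Theorem~\ref{thm:comparison} below needs none of these assumptions.

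Our method is the following. We interpolate between the problem without delay and the delayed problem, and differentiate in the interpolation parameter. The derivative is the expected sum of the local errors along the optimal play. The local error is small wherever the gradient of the value function is nearly affine at the scale of one time step. Up to a drift, both the state and each partial derivative of the value function are martingales along the play. Together they form a martingale in $\R^{d+1}$ that is confined to a graph. Where the graph is not flat this martingale spreads in all $d+1$ directions, and it cannot do so for long on a $d$-dimensional set. We make this quantitative with a convex function whose Monge--Amp\`ere measure is carried by the graph. Differentiating in a parameter and using the linearized equation is the idea of Evans's adjoint method \cite{E}. Convex barriers with prescribed Monge--Amp\`ere measure go back to the estimates of Alexandrov and Krylov \cite[Chapter 2]{K80}. What appears to be new is their use on the graph of the gradient.

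The paper has three further sections and an appendix. Section~\ref{sec:robust} contains the comparison theorem, the delayed strategy and the application to numerical schemes. Section~\ref{sec:impulse} adds impulses. Section~\ref{sec:conclusion} lists what remains open. Three technical arguments are deferred to the Appendix.

\section{Robust Control with Implementation Delay}\label{sec:robust}

Let $W$ be an $m$-dimensional Brownian motion with its augmented filtration. Let $A$ and $U$ be compact metric spaces, and let $\A$ and $\U$ be the sets of progressively measurable processes with values in them. The controller chooses $a\in\A$, the opponent chooses $u\in\U$, and the state in $\R^d$ follows
\begin{equation}\label{eq:state}
dX_t=b(X_t,a_t,u_t)\,dt+\sigma(X_t,a_t,u_t)\,dW_t,\qquad X_0=x.
\end{equation}
With a discount rate $\alpha>0$, the controller receives
\[
J(x;a,u)\triangleq\E\int_0^\infty e^{-\alpha t}f(X_t,a_t,u_t)\,dt .
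\]

\begin{assump}\normalfont\label{ass:data}
The functions $b,\sigma,f$ are bounded and uniformly continuous. They are Lipschitz in $x$, uniformly in $(a,u)$.
\end{assump}

We first recall the game without delay. A map $\beta:\A\to\U$ is \emph{nonanticipating} if controls that agree up to time $t$ have images that agree up to time $t$. Put
\begin{equation}\label{eq:S0}
S^0_t\varphi(x)\triangleq\inf_\beta\sup_{a\in\A}\E\left[\int_0^te^{-\alpha s}f(X_s,a_s,\beta[a]_s)\,ds+e^{-\alpha t}\varphi(X_t)\right].
\end{equation}
Fleming and Souganidis \cite{FS} proved, for bounded Lipschitz $\varphi$, that $S^0_{t+s}\varphi=S^0_tS^0_s\varphi$ and that $S^0_t\varphi$ is the viscosity solution of $\partial_tv+\alpha v=H(x,Dv,D^2v)$ with initial value $\varphi$. Here
\[
H(x,p,N)\triangleq\max_{a\in A}\min_{u\in U}\left\{f+b\cdot p+\tfrac12\operatorname{tr}(\sigma\sigma^{T}N)\right\}(x,a,u).
\]
The operators $S^0_t$ are contractions in the supremum norm $\|\cdot\|$, so these facts extend to bounded uniformly continuous $\varphi$. Their common fixed point $V=\lim_{t\to\infty}S^0_t0$ is the value without delay. It is the bounded viscosity solution, unique by \cite{I}, of the Isaacs equation
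\begin{equation}\label{eq:isaacs}
\alpha V=H(x,DV,D^2V)\quad\text{in }\R^d .
\end{equation}

Now fix a delay $\Delta\in(0,1)$. Under a \emph{delayed rule}, a default action is in force on $[0,\Delta)$, and afterwards $a_t$ is a progressively measurable function of the path $(X_s)_{s\le t-\Delta}$. For each $u\in\U$, equation (\ref{eq:state}) is then solved on consecutive intervals of length $\Delta$. We define
\[
V_\Delta(x)\triangleq\sup_{\text{delayed rules}}\ \inf_{u\in\U}J(x;a,u).
\]

\begin{remark}\normalfont\label{rem:easy}
We have $V_\Delta\le V$. Indeed, given a delayed rule and a nonanticipating $\beta$, the equation $u=\beta[a]$ can also be solved on consecutive intervals of length $\Delta$. Hence $V_\Delta\le S^0_t0+e^{-\alpha t}\|f\|/\alpha$ for every $t$.
\end{remark}

\subsection{Comparison of Two Dynamic Programming Operators}\label{sec:comparison}

Fix a time step $h\in(0,1]$ and constants $L,\Lambda\ge1$ and $\ell\ge0$. Put $\delta\triangleq e^{-\alpha h}$. We write $\|\cdot\|_k$ for the $L^k$ norm of a random variable. A random vector $X$ is a \emph{step from $x$} if
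\begin{equation}\label{eq:step}
|\E[X-x]|\le Lh,\qquad \|X-x\|_{d+6}\le L\sqrt h .
\end{equation}
Consider an operator on continuous functions of at most quadratic growth, of the form
\[
S\varphi(x)=\sup_i\inf_j\left\{c_{ij}(x)+\delta\,\E\varphi(X_{ij}(x))\right\},
\]
or of the same form with $\inf_i\sup_j$. The index sets are arbitrary, and we call each pair $(c,X)=(c_{ij},X_{ij})$ a \emph{play}. The operator is \emph{regular} if every play satisfies, for all $x,y\in\R^d$,
\begin{enumerate}
\item[(i)] $|c(x)|\le\Lambda h$ and $|c(x)-c(y)|\le\Lambda h|x-y|$;
\item[(ii)] $X(x)$ is a step from $x$;
\item[(iii)] $r\triangleq X(x)-X(y)-(x-y)$ has $|\E r|\le\ell h|x-y|$ and $\|r\|_2\le\ell\sqrt h|x-y|$.
\end{enumerate}
The order of the supremum and the infimum plays no role, because we only use the inequality
\begin{equation}\label{eq:basic}
S\varphi(x)-S\psi(y)\le\sup_{\text{plays}}\left\{c(x)-c(y)+\delta\,\E[\varphi(X(x))-\psi(X(y))]\right\}.
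\end{equation}
It shows that $S$ preserves bounded Lipschitz functions and contracts the supremum norm by the factor $\delta$. So $S$ has a unique bounded uniformly continuous fixed point.

Two regular operators $S^0,S^1$ are \emph{consistent} if, for every polynomial $Q$ of degree at most two and every $x$,
\begin{equation}\label{eq:consistent}
|S^1Q(x)-S^0Q(x)|\le Lh^{3/2}\left(\Lambda+|Q(x)|+|DQ(x)|+|D^2Q|\right).
\end{equation}
Let
\begin{equation}\label{eq:exponents}
\gamma\triangleq\frac1{12(d+1)(3d+17)},\qquad \alpha_0\triangleq2(2\ell+\ell^2),\qquad \vartheta\triangleq\min\{1,\alpha/\alpha_0\},
\end{equation}
with $\vartheta=1$ if $\ell=0$.

\begin{theorem}\label{thm:comparison}
If $S^0$ and $S^1$ are regular and consistent, then their fixed points satisfy
\[
\|v^1-v^0\|\le C\Lambda h^{\vartheta\gamma},
\]
where $C$ depends only on $d,\alpha,L,\ell$.
\end{theorem}

The rest of this subsection is the proof. Replacing $S^i$ by $\varphi\mapsto S^i(\Lambda\varphi)/\Lambda$, we may take $\Lambda=1$. Positive constants $c,C$ depend only on $d,\alpha,L,\ell$ and may change from line to line. Define $\eps$ and $s$ by
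\begin{equation}\label{eq:eps}
h=\eps^{6(d+1)(3d+17)},\qquad s\triangleq\sqrt{\eps h},
\end{equation}
so that $\sqrt\eps=h^\gamma$. Let $z$ be a random vector, independent of everything else, with density $\rho$ proportional to $(1+|z|^2)^{-(d+3)/2}$. Let $\rho_s$ be the density of $sz$. The vector $z$ is centered and square integrable. We chose heavy tails in order to have
\begin{equation}\label{eq:kernel}
|D\rho|+|D^2\rho|\le C\rho,\qquad \rho_s(\cdot-y')\le C\left(1+|y-y'|/s\right)^{d+3}\rho_s(\cdot-y).
\end{equation}
A bar denotes convolution with $\rho_s$, that is, $\bar\varphi(y)=\E\varphi(y+sz)$. For $\theta\in[0,1]$ let $w_\theta$ be the bounded uniformly continuous solution of
\begin{equation}\label{eq:w}
w_\theta=(1-\theta)S^0\bar w_\theta+\theta S^1\bar w_\theta .
\end{equation}

\begin{lemma}\label{lem:elementary}
The functions $v^0$, $v^1$ and $w_\theta$ are bounded by $C$ and are $\vartheta$-H\"older with constant $C$. Moreover $\|w_\theta-w_{\theta'}\|\le C|\theta-\theta'|/h$. If $\alpha\ge\alpha_0$, then $\|w_i-v^i\|\le C\sqrt\eps$ for $i=0,1$.
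\end{lemma}

\begin{proof}
By (iii), every play satisfies
\begin{equation}\label{eq:square}
\E|X(x)-X(y)|^2\le(1+\alpha_0h/2)|x-y|^2 .
\end{equation}
By (\ref{eq:basic}) and Jensen's inequality, $\|S^i\varphi\|\le h+\delta\|\varphi\|$, and the H\"older seminorms satisfy $[S^i\varphi]_\vartheta\le2h+e^{-\alpha h/2}[\varphi]_\vartheta$. Convolution increases neither quantity. This gives the first claim, and the second follows from the contraction property.

For the last claim let $\mu\triangleq\sup_{x,y}\{w_i(x)-v^i(y)-|x-y|^2/\sqrt\eps\}$. The noise $sz$ adds at most $C\eps h$ to (\ref{eq:square}), and $\delta(1+\alpha_0h/2)\le e^{-\alpha h/2}$. So (\ref{eq:basic}) yields
\[
\mu\le\delta\mu+C\sqrt\eps\,h+\sup_{t\ge0}\left\{ht-(1-e^{-\alpha h/2})t^2/\sqrt\eps\right\}\le\delta\mu+C\sqrt\eps\,h .
\]
Hence $w_i-v^i\le\mu\le C\sqrt\eps$. The same argument bounds $v^i-w_i$.
\end{proof}

Assume from now on that $\alpha\ge\alpha_0$. The other case is reduced to this one in Section~\ref{app:small}. The function $(\theta,x)\mapsto w_\theta(x)$ is Lipschitz. By the theorems of Rademacher and Fubini, for almost every $\theta\in(0,1)$ it is differentiable at $(\theta,x)$ for almost every $x$. Fix such a $\theta$ and put
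\[
p\triangleq D_xw_\theta,\qquad q\triangleq\partial_\theta w_\theta,\qquad e\triangleq S^1\bar w_\theta-S^0\bar w_\theta .
\]
We have $|p|\le C$ and $|q|\le C/h$. Our goal is to show that
\begin{equation}\label{eq:goal}
|q|\le C\sqrt\eps\quad\text{almost everywhere}.
\end{equation}
Integrating over $\theta$ then gives $\|w_1-w_0\|\le C\sqrt\eps$, and the theorem follows from Lemma~\ref{lem:elementary}.

We measure the oscillation of $p$ at scale $s$, and its distance from affine functions, by
\[
\omega(y)\triangleq\frac1s\|p(y+sz)-\bar p(y)\|_2,\qquad
\eta_j(y)\triangleq\frac1s\inf_{l\text{ affine}}\E|p_j(y+sz)-l(z)|,
\]
and we put $\eta\triangleq\sum_{j=1}^d\eta_j$. Note that $\eta\le d\,\omega$. The integral of $D\rho$ against a constant vanishes, and so does the integral of $D^2\rho$ against an affine function. Hence (\ref{eq:kernel}) gives
\begin{equation}\label{eq:derivs}
|D\bar p|\le C\omega,\qquad |D^2\bar p|\le C\eta/s,
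\end{equation}
and also
\begin{equation}\label{eq:move}
\omega(y')\le C(1+|y-y'|/s)^{d+3}\omega(y),\qquad \eta(y')\le C(1+|y-y'|/s)^{d+3}\eta(y).
\end{equation}

\begin{lemma}\label{lem:error}
For every $x$ and every step $X$ from $x$,
\[
|e(x)|\le Ch^{3/2}+Ch\,\eps^{-(d+4)}\,\E\left[\eta(X)+\sqrt h\,\omega(X)\right].
\]
\end{lemma}

\begin{proof}
Let $Q$ be the second order Taylor polynomial of $\bar w_\theta$ at $x$. Since $D\bar w_\theta=\bar p$, the bounds (\ref{eq:derivs}), (\ref{eq:move}) and (\ref{eq:step}) give, for any step $X'$ from $x$,
\[
\E|\bar w_\theta-Q|(X')\le\frac{C\eta(x)}s\,\E\left[|X'-x|^3\Big(1+\frac{|X'-x|}s\Big)^{d+3}\right]\le Ch\,\eps^{-(d+4)/2}\eta(x).
\]
Together with (\ref{eq:basic}) and (\ref{eq:consistent}), this shows that
\[
|e(x)|\le Ch\,\eps^{-(d+4)/2}\eta(x)+Ch^{3/2}(1+\omega(x)).
\]
With probability at least $3/4$ we have $|X-x|\le2L\sqrt h$. So (\ref{eq:move}) implies $\eta(x)\le C\eps^{-(d+3)/2}\E\eta(X)$, and likewise for $\omega$.
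\end{proof}

The next lemma is the derivative of (\ref{eq:w}) in a direction $(\lambda,\xi)$. The important point is that a single step serves for both $q$ and $p$.

\begin{lemma}\label{lem:direction}
For almost every $x$, every $\lambda\in\{-1,1\}$ and every $\xi\in\R^d$ there is a step $X$ from $x$ such that
\[
\lambda q(x)\le|e(x)|+\delta\lambda\,\E q(Y)+\xi\cdot(\E p(Y)-p(x))+C|\xi|(h+\sqrt h\,\Sigma)+\sqrt\eps\,h,
\]
where $Y\triangleq X+sz$ and $\Sigma\triangleq\|p(Y)-\E p(Y)\|_2$.
\end{lemma}

\begin{proof}
See Section~\ref{app:direction}.
\end{proof}

We now construct the barrier. For a convex function $\Phi_j$ on $\R^{d+1}$, define its Jensen gap on the graph of $p_j$ by
\[
\Gamma_j(y)\triangleq\E\,\Phi_j\big(y+sz,\,p_j(y+sz)\big)-\Phi_j\big(y,\bar p_j(y)\big)\ge0 .
\]
If $\Phi_j$ has bounded second derivatives and $\omega$ is bounded, this gap is $O(s^2)$. The following lemma gains a power of $s$ at the points where the graph is not flat.

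\begin{lemma}\label{lem:barrier}
Let $x_0\in\R^d$, $R\ge1$, $\omega_0\ge1$ and $\eta_0\in(0,1]$. For each $j$ there is a convex $1$-Lipschitz function $\Phi_j$ on $\R^{d+1}$ such that
\[
\Gamma_j(y)\ge c\,s^{2-\frac1{d+1}}\,\frac{\eta_0^2}{\omega_0^3R}
\qquad\text{whenever}\quad |y-x_0|\le R,\quad \omega(y)\le\omega_0,\quad \eta_j(y)\ge\eta_0 .
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the law of $(y',\bar p_j(y'))$ when $y'$ is uniform on the ball of radius $2R$ around $x_0$. Let $\mathbb B$ be the open unit ball of $\R^{d+1}$. By Brenier's theorem \cite{Br}, there is a convex function $\phi$ on $\mathbb B$ whose gradient maps the uniform distribution on $\mathbb B$ to $\nu$. Define
\[
\Phi_j(P)\triangleq\sup_{k\in\mathbb B}\{k\cdot P-\phi(k)\}.
\]
This function is finite, convex and $1$-Lipschitz. If $D\phi(k)=P$, then $k$ is a subgradient of $\Phi_j$ at $P$. Consequently, for a Borel set $E$,
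\begin{equation}\label{eq:MA}
\nu(E)\le t^{d+1}\quad\text{if all subgradients of $\Phi_j$ on $E$ lie in a ball of radius $t$.}
\end{equation}

Fix $y$ as in the statement. Let $P_0\triangleq(y,\bar p_j(y))$ and
\[
Z\triangleq\Big(z,\ \frac{p_j(y+sz)-\bar p_j(y)}s\Big),
\]
so that $\E Z=0$. For a unit vector $k=(k',k'')\in\R^d\times\R$ we have both
\[
\E|k\cdot Z|\ge|k''|\eta_0\qquad\text{and}\qquad\E|k\cdot Z|\ge|k'|\,\E|z_1|-|k''|\omega_0 .
\]
Use the first bound if $|k''|\ge c/\omega_0$, for a small $c$, and the second otherwise. This gives $\E|k\cdot Z|\ge2\tau$ with $\tau\triangleq c\eta_0/\omega_0\le1$.

Consider the set of vectors $\E[\chi Z]$, where $\chi$ ranges over random variables with $|\chi|\le1/2$. It is compact and convex, and its support function is $\frac12\E|k\cdot Z|$. It therefore contains the closed ball of radius $\tau$. If $P=\E[\chi Z]$, then the weight $\chi'\triangleq1+\chi-\E\chi$ takes values in $[0,2]$, has mean one, and satisfies $\E[\chi'Z]=P$.

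Let $k_0$ be a subgradient of $\Phi_j$ at $P_0$, and put
\[
\psi(P)\triangleq\Phi_j(P_0+sP)-\Phi_j(P_0)-s\,k_0\cdot P .
\]
Then $\psi$ is convex and nonnegative, and $\E\psi(Z)=\Gamma_j(y)$. Jensen's inequality with the weight $\chi'$ gives
\[
0\le\psi(P)\le\E[\chi'\psi(Z)]\le2\Gamma_j(y)\qquad\text{for }|P|\le\tau .
\]
So the subgradients of $\psi$ on $\{|P|\le\tau/2\}$ have norm at most $4\Gamma_j(y)/\tau$. Let $E$ be the ball of radius $s\tau/2$ around $P_0$. By (\ref{eq:MA}),
\[
\nu(E)\le\big(4\Gamma_j(y)/(s\tau)\big)^{d+1}.
\]
On the other hand, (\ref{eq:derivs}) and (\ref{eq:move}) give $|D\bar p|\le C\omega_0$ within distance $s$ of $y$. Hence $E$ contains the graph of $\bar p_j$ over the ball of radius $cs\tau/\omega_0$ around $y$, and $\nu(E)\ge(cs\tau/(\omega_0R))^d$. Comparing the two bounds,
\[
\Gamma_j(y)\ge c\,s\tau\Big(\frac{s\tau}{\omega_0R}\Big)^{\frac d{d+1}}\ge c\,s^{2-\frac1{d+1}}\frac{\tau^2}{\omega_0R}.\qedhere
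\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comparison} for $\alpha\ge\alpha_0$]
Since $v^0$ and $v^1$ are bounded, we may assume that $\eps$ is below a small constant. It remains to prove (\ref{eq:goal}). Fix $x_0\in\R^d$ and $\lambda\in\{-1,1\}$. Apply Lemma~\ref{lem:barrier} with
\[
\omega_0=\eps^{-(d+6)},\qquad\eta_0=\eps^{d+5},\qquad R=\eps^{-(2d+11)},
\]
and add constants so that $\Phi_j(x_0,0)=0$. Put $\Gamma\triangleq\sum_j\Gamma_j$ and
\begin{gather*}
\Psi(y,\pi)\triangleq|\pi|^2+\sum_{j=1}^d\Phi_j(y,\pi_j),\qquad (y,\pi)\in\R^d\times\R^d,\\
B(y)\triangleq\Psi(y,p(y))-2d\sqrt{1+|y-x_0|^2},\qquad G\triangleq\lambda q+\sqrt\eps\,B .
\end{gather*}
The function $\Psi$ is convex, and its subgradients at the points $(y,p(y))$ are bounded by $C$. Also
\begin{equation}\label{eq:B}
-C(1+|y-x_0|)\le B(y)\le C-|y-x_0| .
\end{equation}
In particular $G$ is bounded above.

Take a point $x$ at which Lemma~\ref{lem:direction} applies, and a subgradient $(\xi',\xi'')$ of $\Psi$ at $(x,p(x))$. Let $X$, $Y$ and $\Sigma$ be given by that lemma for $\xi=\sqrt\eps\,\xi''$. Since $|\E Y-x|\le Lh$, convexity gives
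\[
\Psi(x,p(x))\le\Psi(\E Y,\E p(Y))-\xi''\cdot(\E p(Y)-p(x))+Ch .
\]
Apply Jensen's inequality to each $\Phi_j$ and the vector $(X,\bar p_j(X))$. With the definitions of $\Gamma$ and $\Sigma$, this gives
\[
\Psi(\E Y,\E p(Y))\le\E\Psi(Y,p(Y))-\Sigma^2-\E\Gamma(X).
\]
By Taylor's formula and (\ref{eq:step}), $\E\sqrt{1+|Y-x_0|^2}\le\sqrt{1+|x-x_0|^2}+Ch$. Therefore
\[
B(x)\le\E B(Y)-\xi''\cdot(\E p(Y)-p(x))-\Sigma^2-\E\Gamma(X)+Ch .
\]
Multiply this by $\sqrt\eps$ and add the inequality of Lemma~\ref{lem:direction}. The terms containing $\E p(Y)-p(x)$ cancel. Using $C\sqrt h\,\Sigma\le\frac12\Sigma^2+C'h$, we obtain
\[
G(x)\le\delta\,\E G(Y)+\sqrt\eps\,(1-\delta)\E B(Y)+|e(x)|-\sqrt\eps\left(\tfrac12\Sigma^2+\E\Gamma(X)\right)+C\sqrt\eps\,h .
\]
We bound the terms on the right. The vector $Y$ has a density, so $\E G(Y)\le\esssup G$. By (\ref{eq:B}) and Jensen's inequality, $(1-\delta)\E B(Y)\le Ch-ch\,\E|X-x_0|$. Conditioning on $X$ shows that $\Sigma^2\ge\eps h\,\E\omega(X)^2$. With Lemma~\ref{lem:error} we arrive at
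\begin{equation}\label{eq:max}
G(x)\le\delta\esssup G+C\sqrt\eps\,h+h\,\E\left[\Theta_+(X)-\Theta_-(X)\right],
\end{equation}
where
\[
\Theta_+\triangleq C\eps^{-(d+4)}\big(\eta+\sqrt h\,\omega\big),\qquad
\Theta_-(y)\triangleq\sqrt\eps\left(\tfrac12\eps\,\omega(y)^2+\frac{\Gamma(y)}h+c|y-x_0|\right).
\]
We claim that $\Theta_+-\Theta_-\le C\eps$ at every point $y$. Note that $\Theta_+\le C\eps^{-(d+4)}\omega$. There are four cases.
\begin{enumerate}
\item If $\omega(y)>\omega_0$, then $\Theta_-\ge\frac12\eps^{-1/2}\eps^{-(d+4)}\omega\ge\Theta_+$, because $\eps$ is small. In the remaining cases $\omega(y)\le\omega_0$, and so $\Theta_+\le C\eps^{-(2d+10)}$.
\item If $|y-x_0|>R$, then $\Theta_-\ge c\,\eps^{-1/2}\eps^{-(2d+10)}\ge\Theta_+$.
\item If $\eta_j(y)<\eta_0$ for all $j$, then $\Theta_+\le C\eps+C\sqrt h\,\eps^{-(2d+10)}\le C\eps$, by (\ref{eq:eps}).
\item Otherwise Lemma~\ref{lem:barrier} applies for some $j$. We have $s^{-1/(d+1)}\ge\eps^{-(9d+51)}$ by (\ref{eq:eps}), and $\eta_0^2/(\omega_0^3R)=\eps^{7d+39}$. Hence
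\[
\Theta_-\ge c\,\eps^{3/2}\,\eps^{-(9d+51)}\,\eps^{7d+39}=c\,\eps^{-1/2}\eps^{-(2d+10)}\ge\Theta_+ .
\]
\end{enumerate}
This proves the claim. Now (\ref{eq:max}) gives $(1-\delta)\esssup G\le C\sqrt\eps\,h$, and so $\esssup G\le C\sqrt\eps$. By (\ref{eq:B}), $\lambda q\le C\sqrt\eps$ almost everywhere on the unit ball around $x_0$. Since $x_0$ and $\lambda$ were arbitrary, (\ref{eq:goal}) follows.
\end{proof}

\subsection{An Algorithm for the Delayed Controller}\label{sec:algorithm}

We return to the game and construct a delayed rule. The idea is to revise the action on a time grid that is much coarser than the delay, and to let the opponent choose the pending action.

\medskip\noindent\underline{First stage}: Put $h\triangleq\Delta^{2/3}$ and define
\begin{equation}\label{eq:S1}
S^1\varphi(x)\triangleq\sup_{a\in A}\ \inf_{a'\in A,\,u\in\U}\E\left[\int_0^he^{-\alpha t}f(X_t,a_t,u_t)\,dt+\delta\varphi(X_h)\right],
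\end{equation}
where $a_t=a'$ on $[0,\Delta)$ and $a_t=a$ on $[\Delta,h]$. Compute the fixed point $v^1$. It is a function of $x$ alone.

\medskip\noindent\underline{Second stage}: Choose $\hat a(x)$ attaining the supremum in $S^1v^1(x)$ up to $h^2$. The infimum in (\ref{eq:S1}) is uniformly continuous in $x$, uniformly in $a$. So $\hat a$ can be taken constant on the cells of a countable Borel partition.

\medskip\noindent\underline{Third stage}: At each time $kh$, observe the state and order the action $\hat a(X_{kh})$. It is in force on $[kh+\Delta,(k+1)h+\Delta)$.

\begin{lemma}\label{lem:game}
The operators $S^0_h$ and $S^1$ are regular and consistent, with constants independent of $\Delta$. The constant $\ell$ depends only on the Lipschitz constants of $b$ and $\sigma$ in $x$, and is zero if they are zero.
\end{lemma}

\begin{proof}
See Section~\ref{app:game}.
\end{proof}

From here on, $\alpha_0$ and $\vartheta$ are defined by (\ref{eq:exponents}) with this $\ell$. Constants may also depend on $m$ and on the bounds and Lipschitz constants in Assumption~\ref{ass:data}.

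\begin{theorem}\label{thm:delay}
Under Assumption~\ref{ass:data}, for every $\alpha>0$ and $\Delta\in(0,1)$,
\[
0\le V-V_\Delta\le C\Delta^{2\vartheta\gamma/3}\quad\text{on }\R^d .
\]
The rule constructed above earns at least $V-C\Delta^{2\vartheta\gamma/3}$ against every $u\in\U$.
\end{theorem}

\begin{proof}
Fix $u\in\U$ and condition on the history up to time $kh$. The pending action becomes a constant, and $u$ becomes a control adapted to the later increments of $W$. This is the usual conditioning argument for controlled diffusions \cite{CTT}. By the choice of $\hat a$,
\[
\E\left[\int_{kh}^{(k+1)h}e^{-\alpha(t-kh)}f(X_t,a_t,u_t)\,dt+\delta v^1(X_{(k+1)h})\,\Big|\,\mathcal F_{kh}\right]\ge v^1(X_{kh})-h^2 .
\]
Multiply by $\delta^k$, take expectations and sum over $k$ to get $J(x;a,u)\ge v^1(x)-Ch$. The fixed point of $S^0_h$ is $V$. So Lemma~\ref{lem:game} and Theorem~\ref{thm:comparison} give $v^1\ge V-Ch^{\vartheta\gamma}$. The inequality $V_\Delta\le V$ is Remark~\ref{rem:easy}.
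\end{proof}

For $\alpha\ge\alpha_0$ this is (\ref{eq:intro}).

\begin{remark}\normalfont\label{rem:half}
No exponent above $1/2$ is possible. Take $X=x+W$ in one dimension, $A=[-1,1]$ and $f=-|\sin x-a|$, so that $V=0$. Given the history up to $t-\Delta$, the conditional mean of $|\sin X_t-a_t|$ is at least $c\sqrt\Delta$ when $|\cos X_{t-\Delta}|\ge1/2$. Hence $V_\Delta\le-c\sqrt\Delta$.
\end{remark}

\subsection{Example: Numerical Schemes for Isaacs Equations}

Let $\zeta$ be a bounded centered random vector in $\R^m$ with identity covariance. The semi-Lagrangian scheme for (\ref{eq:isaacs}), in the form studied for control problems by Camilli and Falcone \cite{CF}, is
\begin{equation}\label{eq:SL}
v_h(x)=\max_{a\in A}\min_{u\in U}\left\{hf(x,a,u)+e^{-\alpha h}\,\E\,v_h\big(x+hb(x,a,u)+\sqrt h\,\sigma(x,a,u)\zeta\big)\right\}.
\end{equation}

\begin{corollary}\label{cor:scheme}
Under Assumption~\ref{ass:data}, $\|v_h-V\|\le Ch^{\vartheta\gamma}$ for $h\in(0,1]$, where $C$ also depends on the bound on $\zeta$. If the scheme is solved on a grid of mesh $k$ with multilinear interpolation, the error is at most $C(h^{\vartheta\gamma}+k^\vartheta/h)$.
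\end{corollary}

\begin{proof}
The operator $S$ on the right of (\ref{eq:SL}) is regular. A direct computation shows that it has the expansion (\ref{eq:expansion}) below on quadratic polynomials. So it is consistent with $S^0_h$, and Theorem~\ref{thm:comparison} applies. Let $I$ be the interpolation operator. Then $IS$ is a $\delta$-contraction, and $\|ISv_h-v_h\|=\|Iv_h-v_h\|\le Ck^\vartheta$ by Lemma~\ref{lem:elementary}. Hence the fixed point of $IS$ is within $Ck^\vartheta/h$ of $v_h$.
\end{proof}

\section{Interventions with a Fixed Cost}\label{sec:impulse}

We now allow the controller to move the state by impulses, as the central bank and the firm of \cite{BE} do. The size of an impulse is fixed when it is ordered. This is the less favorable convention for her, so the guarantee below also holds if she may choose the size at execution.

\subsection{Problem setup}

An impulse $y\in\Xi$ moves the state from $x$ to $x+y$ and costs $K(y)$. The choice $y=0$ stands for no intervention.

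\begin{assump}\normalfont\label{ass:impulse}
The set $\Xi\subset\R^d$ contains $0$ and is closed under addition. The cost is subadditive, $K(0)=0$, and $K(y)\ge K_0>0$ for $y\ne0$. Finally, $\alpha\ge\alpha_0$.
\end{assump}

A delayed rule now also places orders $y_i$ at times $T_i$, on the basis of the state observed so far, with $T_{i+1}-T_i\ge\Delta$. The order $y_i$ is executed at time $T_i+\Delta$, and $\E\sum_ie^{-\alpha(T_i+\Delta)}K(y_i)$ is subtracted from $J$. To describe the problem without delay, put
\[
M\varphi(x)\triangleq\sup_{y\in\Xi}\{\varphi(x+y)-K(y)\}.
\]
The operator $M$ is monotone and nonexpansive, does not increase Lipschitz constants, and satisfies $M\varphi\ge\varphi$ and $M^2=M$. The fixed point $V^t$ of $MS^0_t$ is the value when there is no delay and impulses are allowed at the multiples of $t$. Our benchmark is
\[
V^*\triangleq\sup_{t>0}V^t,
\]
which allows immediate impulses on arbitrarily fine grids.

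\subsection{Solution}

We reduce the problem to Theorem~\ref{thm:comparison} by treating the gain from impulses as a running reward. Let $h=\Delta^{2/3}$ and $n\triangleq h^{-2\gamma/5}$, so that $n\ge1$ and $nh\le1$. Let $\varphi$ be the bounded solution of the penalized equation
\begin{equation}\label{eq:penalized}
\varphi=(1-nh)S^0_h\varphi+nh\,MS^0_h\varphi .
\end{equation}
As in Lemma~\ref{lem:elementary}, $\varphi$ is bounded and Lipschitz with constant $C$. Therefore
\begin{equation}\label{eq:short}
\|S^1\varphi-\varphi\|\le C\sqrt h,\qquad\|S^0_t\varphi-\varphi\|\le C\sqrt h\quad\text{for }t\le h .
\end{equation}
In this section constants may depend on $K_0$.

\begin{lemma}\label{lem:penalized}
We have $V^*\le\varphi+Cn^{-1/2}$.
\end{lemma}

\begin{proof}
Let $\psi\triangleq MS^0_h\varphi$. Then $S^0_h\varphi\le\varphi\le\psi$. Mollifying $\psi$ at scale $n^{-1/2}$ gives a function $\psi_n$ with $\|\psi_n-\psi\|\le Cn^{-1/2}$, bounded gradient, and $|D^2\psi_n|\le Cn^{1/2}$. By It\^o's formula, $S^0_h\psi_n\ge\psi_n-Cn^{1/2}h$. Hence, for $C'$ large, the function $\psi_n-C'n^{-1/2}$ lies below its image under the monotone contraction $(1-nh)S^0_h+nh\,\psi$. The fixed point of this contraction is $\varphi$. So $\varphi\ge\psi-Cn^{-1/2}$, and
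\[
M\varphi\le M\psi=\psi\le\varphi+Cn^{-1/2}.
\]

For $r\ge0$ let $\varphi_r\triangleq S^0_{h\lceil r/h\rceil-r}\varphi$. The semigroup property and $S^0_h\varphi\le\varphi$ give $S^0_t\varphi_{r+t}\le\varphi_r$ for all $r,t\ge0$. By (\ref{eq:short}), $M\varphi_r\le\varphi_r+\kappa K_0$ with $\kappa=Cn^{-1/2}$. It follows that
\[
\varphi_r(x+y)-\varphi_r(x)\le(1+\kappa)K(y)\qquad\text{for all }y\in\Xi .
\]
Thus $\tilde\varphi_r\triangleq\varphi_r/(1+\kappa)+\kappa\|f\|/\alpha$ satisfies $M\tilde\varphi_r=\tilde\varphi_r$. The running reward over a period of length $t$ is at most $\|f\|(1-e^{-\alpha t})/\alpha$, so we also have $S^0_t\tilde\varphi_{r+t}\le\tilde\varphi_r$. Therefore $(MS^0_t)^k\tilde\varphi_{kt}\le\tilde\varphi_0$ for all $k$. The functions $\tilde\varphi_{kt}$ are uniformly bounded, so the left side tends to $V^t$. Finally, $\tilde\varphi_0\le\varphi+C\kappa$.
\end{proof}

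\begin{theorem}\label{thm:impulse}
Under Assumptions~\ref{ass:data} and \ref{ass:impulse}, there is a delayed rule with at most one pending impulse that earns at least
\[
V^*(x)-C\Delta^{2\gamma/15}
\]
from every $x$ and against every $u\in\U$.
\end{theorem}

\begin{proof}
Put $g\triangleq n(MS^0_h\varphi-S^0_h\varphi)$. Its supremum norm and its Lipschitz constant are at most $Cn$. So the operators $S^0_h+hg$ and $S^1+hg$ are regular and consistent with $\Lambda=Cn$. By (\ref{eq:penalized}), the fixed point of the first is $\varphi$. Let $\varphi^1$ be the fixed point of the second. Its Lipschitz constant is at most $Cn$, and Theorem~\ref{thm:comparison} gives
\begin{equation}\label{eq:phi1}
\|\varphi^1-\varphi\|\le Cnh^\gamma .
\end{equation}
With (\ref{eq:short}) this implies $\|S^1\varphi^1-S^0_h\varphi\|\le Cnh^\gamma$. Inserting this in $\varphi^1=S^1\varphi^1+hg$, we find
\begin{equation}\label{eq:mix}
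\varphi^1\le(1-nh)S^1\varphi^1+nh\,MS^1\varphi^1+Cn^2h^{1+\gamma}.
\end{equation}

Define $S^{1,y}$ as in (\ref{eq:S1}), with the impulse $y$ executed and paid for at time $\Delta$. Let $\tilde S\triangleq\sup_{y\in\Xi}S^{1,y}$. Compare the state started at $x$ and shifted at time $\Delta$ with the state started at $x+y$, under the same controls. Since $b$ and $\sigma$ are bounded, they differ by at most $C\sqrt\Delta$ in $L^2$ at time $\Delta$. By the Lipschitz assumption, this remains so up to time $h$. Consequently
\[
\tilde S\varphi^1\ge S^1\varphi^1,\qquad\tilde S\varphi^1\ge MS^1\varphi^1-Cn\sqrt\Delta .
\]
As $\sqrt\Delta\le h^\gamma$, inequality (\ref{eq:mix}) yields $\varphi^1\le\tilde S\varphi^1+Cn^2h^{1+\gamma}$.

At each time $kh$, order an action and an impulse that attain $\tilde S\varphi^1(X_{kh})$ up to $h^2$, chosen as in Section~\ref{sec:algorithm}. The orders are $h>\Delta$ apart. By the summation in the proof of Theorem~\ref{thm:delay}, this rule earns at least $\varphi^1-Cn^2h^\gamma$. By (\ref{eq:phi1}) and Lemma~\ref{lem:penalized}, it earns at least $V^*-C(n^{-1/2}+n^2h^\gamma)$. Both $n^{-1/2}$ and $n^2h^\gamma$ equal $h^{\gamma/5}=\Delta^{2\gamma/15}$.
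\end{proof}

\subsection{Example: Exchange Rate Intervention Under Ambiguity}

Consider a version of the central bank problem of \cite{BE} with $d$ exchange rates. Their deviations from target follow $dX_t=b(a_t,u_t)dt+\sigma(a_t,u_t)dW_t$. Here $a$ is the stance of monetary policy, and $u$ describes the unknown response of the market, including its effect on volatilities and correlations. The bank suffers the running loss $\min\{|x|^2,\bar x^2\}$, and can move the rates by $y\ne0$ at the cost $K_0+K_1|y|$. The coefficients do not depend on the state, so $\ell=\alpha_0=0$. Theorem~\ref{thm:impulse} therefore applies for every discount rate and every $K_1\ge0$, even if some rates are pegged or perfectly correlated.

\section{Conclusion}\label{sec:conclusion}

We have shown that the price of an implementation delay is bounded by a power of the delay, even against an opponent who controls the volatility and reacts at once. The underlying estimate compares any two regular dynamic programming operators that agree approximately on quadratic polynomials. It also gives an algebraic convergence rate for degenerate Isaacs equations.

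Our exponents are small, and we do not claim that they are sharp. The best exponent in Theorem~\ref{thm:delay} is at most $1/2$ by Remark~\ref{rem:half}. We do not know whether it must depend on the dimension. We have treated only bounded data, an infinite horizon and the whole space. In particular, the unbounded rewards in the examples of \cite{BE} are not covered as they stand. Finite horizons, ruin at a boundary, and finite difference schemes with state-dependent weights would need further arguments.

\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:direction}}\label{app:direction}

Let $w$ be differentiable at $(\theta,x)$. Put $\theta_t\triangleq\theta+t\lambda$, $x_t\triangleq x+t\xi$ and $S_\theta\triangleq(1-\theta)S^0+\theta S^1$. We let $t\downarrow0$ with $h$ and $\eps$ fixed. By (\ref{eq:w}),
\[
w_{\theta_t}(x_t)-w_\theta(x)=t\lambda\,(S^1\bar w_{\theta_t}-S^0\bar w_{\theta_t})(x_t)+\left[S_\theta\bar w_{\theta_t}(x_t)-S_\theta\bar w_\theta(x)\right].
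\]
The first term is $t\lambda e(x)+o(t)$, by continuity. By (\ref{eq:basic}), the bracket is at most
\[
th|\xi|+\delta\sup_{X,r}\E\left[\bar w_{\theta_t}(X+t(\xi+r))-\bar w_\theta(X)\right].
\]
The supremum is over steps $X$ from $x$ and random vectors $r$ with $|\E r|\le\ell h|\xi|$ and $\|r\|_2\le\ell\sqrt h|\xi|$.

The functions $\bar w_{\theta_t}$ have uniformly bounded second derivatives. Also $\|D\bar w_{\theta_t}-\bar p\|=O(t)$, because $w$ is Lipschitz in $\theta$ and $D\rho_s$ is integrable. Hence, uniformly in $(X,r)$,
\[
\E\left[\bar w_{\theta_t}(X+t(\xi+r))-\bar w_{\theta_t}(X)\right]=t\,\E[(\xi+r)\cdot\bar p(X)]+O(t^2).
\]
By (\ref{eq:kernel}) and (\ref{eq:step}), the density of $Y=X+sz$ is at most $C\eps^{-(d+3)/2}\rho_s(\cdot-x)$ for every step $X$. The quotients $(w_{\theta_t}-w_\theta)/t$ are bounded and converge to $\lambda q$ almost everywhere. By dominated convergence, uniformly in $X$,
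\[
\E\left[\bar w_{\theta_t}(X)-\bar w_\theta(X)\right]=t\lambda\,\E q(Y)+o(t).
\]
Dividing by $t$ and passing to the limit gives
\[
\lambda q(x)+\xi\cdot p(x)\le|e(x)|+h|\xi|+\delta\sup_{X,r}\left\{\lambda\,\E q(Y)+\E[(\xi+r)\cdot\bar p(X)]\right\}.
\]
Choose $(X,r)$ within $\sqrt\eps\,h$ of the supremum. We have $\E\bar p(X)=\E p(Y)$ and $\|\bar p(X)-\E p(Y)\|_2\le\Sigma$. Since $p$ is bounded,
\[
|\E[r\cdot\bar p(X)]|\le C|\xi|(h+\sqrt h\,\Sigma),\qquad(1-\delta)|\xi\cdot\E p(Y)|\le C|\xi|h .
\]
The lemma follows. \qed

\subsection{Small Discount Rates in Theorem~\ref{thm:comparison}}\label{app:small}

Let $\alpha<\alpha_0$ and $\Lambda=1$. By Lemma~\ref{lem:elementary}, $v^0$ is $\vartheta$-H\"older. Mollifying it at scale $h^\gamma$ gives a bounded function $g$ with $\|g-v^0\|\le Ch^{\vartheta\gamma}$ and Lipschitz constant at most $Ch^{(\vartheta-1)\gamma}$. The operators
\[
\tilde S^i\varphi\triangleq e^{-\alpha_0h}S^i\varphi+(1-e^{-\alpha_0h})g,\qquad i=0,1,
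\]
are regular and consistent, with discount rate $\alpha+\alpha_0$, the same $L$ and $\ell$, and $\Lambda=Ch^{(\vartheta-1)\gamma}$. By the case already proved, their fixed points satisfy $\|\tilde v^1-\tilde v^0\|\le Ch^{\vartheta\gamma}$. Since $\tilde S^0v^0-v^0=(1-e^{-\alpha_0h})(g-v^0)$, we have $\|\tilde v^0-v^0\|\le\|g-v^0\|$. So $\tilde v^1$ is within $Ch^{\vartheta\gamma}$ of both $v^0$ and $g$. Finally,
\[
S^1\tilde v^1-\tilde v^1=(e^{\alpha_0h}-1)(\tilde v^1-g),
\]
and therefore $\|v^1-\tilde v^1\|\le C\|\tilde v^1-g\|\le Ch^{\vartheta\gamma}$. \qed

\subsection{Proof of Lemma~\ref{lem:game}}\label{app:game}

For both operators, a play consists of a fixed pair of processes $(a,u)\in\A\times\U$. The vector $X(x)$ is the solution of (\ref{eq:state}) at time $h$, and $c(x)$ is the expected discounted reward on $[0,h]$. Property (ii) follows from the boundedness of $b,\sigma$ and the Burkholder--Davis--Gundy inequality. For two starting points, Gronwall's lemma gives $\|X^x_t-X^y_t\|_2\le C_0|x-y|$ on $[0,1]$, where $C_0$ depends only on the Lipschitz constants of $b$ and $\sigma$. This gives (i). It also gives (iii), because $r$ is the sum of the integrals of the differences of the drifts and of the volatilities.

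Let $Q$ be a polynomial of degree at most two, and let $\mathcal E$ denote any quantity bounded by the right side of (\ref{eq:consistent}), for a suitable $L$. Put
\[
F(a,u)\triangleq f(x,a,u)+b(x,a,u)\cdot DQ(x)+\tfrac12\operatorname{tr}\big(\sigma\sigma^T(x,a,u)D^2Q\big).
\]
By It\^o's formula and the bound $\|X_t-x\|_2\le C\sqrt h$, every play satisfies
\[
c(x)+\delta\,\E Q(X(x))=(1-\alpha h)Q(x)+\E\int_0^hF(a_t,u_t)\,dt+\mathcal E .
\]
For $S^0_h$, the controller can use a constant maximizer of $\min_uF$. The opponent can use $\beta[a]_t=\hat u(a_t)$, where $\hat u(a)$ is a Borel minimizer of $F(a,\cdot)$. Hence
\begin{equation}\label{eq:expansion}
S^0_hQ(x)=(1-\alpha h)Q(x)+hH(x,DQ(x),D^2Q)+\mathcal E .
\end{equation}
For $S^1$, the value of the integral is $(h-\Delta)\max_a\min_uF+\Delta\min_{a,u}F$. Since $\Delta=h^{3/2}$, the expansion (\ref{eq:expansion}) holds for $S^1$ as well. \qed

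{\small
\begin{thebibliography}{99}

\bibitem{BS} A.~Bar-Ilan and W.~C. Strange. Investment lags. {\em American Economic Review}, 86:610--622, 1996.

\bibitem{BSu} A.~Bar-Ilan and A.~Sulem. Explicit solution of inventory problems with delivery lags. {\em Math. Oper. Res.}, 20:709--720, 1995.

\bibitem{BJ} G.~Barles and E.~R. Jakobsen. On the convergence rate of approximation schemes for Hamilton--Jacobi--Bellman equations. {\em M2AN Math. Model. Numer. Anal.}, 36:33--54, 2002.

\bibitem{BaS} G.~Barles and P.~E. Souganidis. Convergence of approximation schemes for fully nonlinear second order equations. {\em Asymptotic Anal.}, 4:271--283, 1991.

\bibitem{BE} E.~Bayraktar and M.~Egami. The effects of implementation delay on decision-making under uncertainty. {\em Stochastic Process. Appl.}, 117:333--358, 2007. arXiv:math/0703833.

\bibitem{BMZ} J.~F. Bonnans, S.~Maroso, and H.~Zidani. Error estimates for stochastic differential games: the adverse stopping case. {\em IMA J. Numer. Anal.}, 26:188--212, 2006.

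\bibitem{Br} Y.~Brenier. Polar factorization and monotone rearrangement of vector-valued functions. {\em Comm. Pure Appl. Math.}, 44:375--417, 1991.

\bibitem{BP} B.~Bruder and H.~Pham. Impulse control problem on finite horizon with execution delay. {\em Stochastic Process. Appl.}, 119:1436--1469, 2009.

\bibitem{CS} L.~A. Caffarelli and P.~E. Souganidis. A rate of convergence for monotone finite difference approximations to fully nonlinear, uniformly elliptic PDEs. {\em Comm. Pure Appl. Math.}, 61:1--17, 2008.

\bibitem{CF} F.~Camilli and M.~Falcone. An approximation scheme for the optimal control of diffusion processes. {\em RAIRO Mod\'el. Math. Anal. Num\'er.}, 29:97--122, 1995.

\bibitem{CTT} J.~Claisse, D.~Talay, and X.~Tan. A pseudo-Markov property for controlled diffusion processes. {\em SIAM J. Control Optim.}, 54:1017--1029, 2016.

\bibitem{EJ} L.~G. Epstein and S.~Ji. Ambiguous volatility and asset pricing in continuous time. {\em Review of Financial Studies}, 26:1740--1786, 2013.

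\bibitem{E} L.~C. Evans. Adjoint and compensated compactness methods for Hamilton--Jacobi PDE. {\em Arch. Ration. Mech. Anal.}, 197:1053--1088, 2010.

\bibitem{FS} W.~H. Fleming and P.~E. Souganidis. On the existence of value functions of two-player, zero-sum stochastic differential games. {\em Indiana Univ. Math. J.}, 38:293--314, 1989.

\bibitem{HH} S.~Hamad\`ene and I.~Hdhiri. Optimal stochastic impulse control problem with delay with actions decided at the execution time. arXiv:2601.15803, 2026.

\bibitem{I} H.~Ishii. On uniqueness and existence of viscosity solutions of fully nonlinear second-order elliptic PDEs. {\em Comm. Pure Appl. Math.}, 42:15--45, 1989.

\bibitem{J04} E.~R. Jakobsen. On error bounds for approximation schemes for non-convex degenerate elliptic equations. {\em BIT}, 44:269--285, 2004.

\bibitem{J06} E.~R. Jakobsen. On error bounds for monotone approximation schemes for multi-dimensional Isaacs equations. {\em Asymptotic Anal.}, 49:249--273, 2006.

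\bibitem{JPR} E.~R. Jakobsen, A.~Picarelli, and C.~Reisinger. Improved order 1/4 convergence for piecewise constant policy approximation of stochastic control problems. {\em Electron. Commun. Probab.}, 24, 2019. arXiv:1901.01193.

\bibitem{K80} N.~V. Krylov. {\em Controlled Diffusion Processes}. Springer, New York, 1980.

\bibitem{K99} N.~V. Krylov. Approximating value functions for controlled degenerate diffusion processes by using piece-wise constant policies. {\em Electron. J. Probab.}, 4(2), 1999.

\bibitem{K15} N.~V. Krylov. On the rate of convergence of finite-difference approximations for elliptic Isaacs equations in smooth domains. {\em Comm. Partial Differential Equations}, 40:1393--1407, 2015.

\bibitem{LMBR} P.~Liotet, D.~Maran, L.~Bisi, and M.~Restelli. Delayed reinforcement learning by imitation. arXiv:2205.05569, 2022.

\bibitem{OS} B.~{\O}ksendal and A.~Sulem. Optimal stochastic impulse control with delayed reaction. {\em Appl. Math. Optim.}, 58:243--255, 2008.

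\bibitem{SZ} Y.~F. Saporito and J.~Zhang. Stochastic control with delayed information and related nonlinear master equation. {\em SIAM J. Control Optim.}, 57:693--717, 2019.

\bibitem{T} O.~Turanova. Error estimates for approximations of nonhomogeneous nonlinear uniformly elliptic equations. {\em Calc. Var. Partial Differential Equations}, 54:2939--2983, 2015.

\end{thebibliography}
}
\end{document}
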